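\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\St}{{\mathbb S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Viscous ideal gases without heat conduction]{Global weak solutions for
planar flows of a viscous ideal gas without heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The full compressible Navier--Stokes equations for an ideal polytropic gas with
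constant viscosities and zero heat conductivity are studied on the
two-dimensional torus. Viscous heating is retained, and no cold pressure is added.
Global weak solutions with conserved total energy are constructed for arbitrarily
large data with finite energy and specific entropy bounded from below.
Vacuum is allowed. The result covers all adiabatic exponents $1<\gamma\le 5/3$
and all viscosities with $\mu>0$ and $2\mu+3\lambda\ge0$, and the solutions
have the weak--strong uniqueness property. The starting point is to split
the thermodynamic variables into a homogeneous function of the mass and entropy
densities, which determines the pressure, and a fraction that decreases along
the flow. Concentrations are excluded by an interaction Morawetz estimate, and
pressure oscillations are handled by a sharp quasiconvexity inequality.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

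\section{Introduction}

Friction in a gas turns kinetic energy into heat, and the heat acts back on the
motion through the pressure. The simplest model of this feedback is the
Navier--Stokes system for an ideal gas in which heat conduction is neglected.
Whether this system has global solutions for large data in more than one space
dimension has remained open. The available theories either remove the viscous
heating or rely on heat conduction and a modified state equation.
In this paper, we solve the problem for periodic planar flows, in the class of
weak solutions and in the whole physical range of the material constants.

\subsection{Model equations}

The density $\rho$, velocity $u$, and pressure $p$ of the gas satisfy
\begin{align}
  \pa_t\rho+\diver(\rho u) &= 0, \label{1.mass}\\
  \pa_t(\rho u)+\diver(\rho u\otimes u)+\na p &= \diver\St(\na u), \label{1.mom}\\
  \pa_t p+\diver(pu)+(\gamma-1)p\diver u &= (\gamma-1)\Phi(\na u) \label{1.p}
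\end{align}
in $Q_T=\T^2\times(0,T)$, where $\T^2=\R^2/{\mathbb Z}^2$ and $T>0$ is arbitrary.
The viscous stress and the dissipation function are
$$
  \St(A)=\mu(A+A^\top)+\lambda(\tr A){\mathbb I},\quad \Phi(A)=\St(A):A,
$$
with constants $\mu$ and $\lambda$. Equation \eqref{1.p} is the balance of the
internal energy $p/(\gamma-1)$; see Section \ref{sec.model}. We prescribe
\begin{equation}\label{1.ic}
  (\rho,\rho u,p)(0)=(\rho^0,m^0,p^0)\quad\mbox{in }\T^2.
\end{equation}
Smooth solutions conserve the total energy
$$
  E(t)=\int_{\T^2}\Big(\frac12\rho|u|^2+\frac{p}{\gamma-1}\Big)dx.
$$

\subsection{State of the art}

System \eqref{1.mass}--\eqref{1.p} is well understood in one space dimension,
for small \cite{LiZe99} and large data \cite{Li20}. In several dimensions,
global solutions are known near constant states; see \cite{DuMa08}.

For barotropic fluids, large-data weak solutions go back to Lions \cite{Lio98}
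and Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP01}. Later extensions include
non-monotone pressures \cite{BrJa18}, planar isothermal flows \cite{PlWe15,Yu26},
and smaller adiabatic exponents in three dimensions \cite{HPZ26}.
The results closest to ours concern \eqref{1.mass}--\eqref{1.p} with the
right-hand side of \eqref{1.p} deleted, so that the entropy is purely transported.
This model was considered in \cite[Chapter 8]{Lio98} and solved by Maltese et al.\
\cite{MMM16}, who already used the variable $p^{1/\gamma}$. The two-fluid models of
\cite{NoPo20,VWY19,Wen21} have a similar structure. In these models, the
dissipated energy leaves the system, and the energy inequality bounds $\na u$ in
$L^2(Q_T)$. No such bound is available for \eqref{1.mass}--\eqref{1.p}.

Viscous heating is included in the theory of Feireisl and Novotn\'y
\cite{Fei04,FeNo09}. It requires a heat conductivity that grows with the temperature
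and a cold component in the pressure, which excludes the ideal gas law.
Bresch and Desjardins \cite{BrDe07} use heat conduction, special density-dependent
viscosities, and a cold pressure near vacuum. For heat-conducting ideal gases with
constant coefficients, weak solutions exist if the energy is small \cite{Hof97}.
We are not aware of a large-data existence result for
\eqref{1.mass}--\eqref{1.p} in two or three dimensions without symmetry.

\subsection{Key ideas}

Druet and J\"ungel \cite{DrJu20} solved a model for mixtures driven by Darcy's law
by observing that the pressure depends on the densities only through a positively
homogeneous function $w$. This function satisfies an equation of its own, and the
fractions $\rho_i/w$ are transported. We use the same decomposition, with the mass
and entropy densities in the place of the species. For an ideal gas,
$w=p^{1/\gamma}$, and
\begin{equation}\label{1.w}
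  \pa_t w+\diver(wu)=\sigma:=\alpha p^{-\alpha}\Phi(\na u),\quad
  (\pa_t+u\cdot\na)\frac{\rho}{w}=-\frac{\rho\sigma}{w^2}\le 0,
\end{equation}
where $\alpha=1-1/\gamma$. The first equation bounds $p^{-\alpha}\Phi(\na u)$ in
$L^1(Q_T)$. The second one gives $\rho^\gamma\le Cp$, which replaces the cold
pressure. Two difficulties remain.

First, these bounds are exactly critical in two dimensions: they control the energy
density in $L^1$ and no better. We gain integrability of $\rho|u|^2$ from an
interaction Morawetz estimate. Such estimates come from dispersive equations
\cite{CKSTT04} and are closely related to the Radon transform bounds of Plotnikov and
Weigant \cite{PlWe15}. The equi-integrability of $p$ and Lions's effective viscous
flux identity are then derived from the equation for $w$. Since $\sigma$ is only
integrable, we truncate the test functions, in the spirit of \cite{BoMu92}.

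Second, concentrations of $\sigma$ may create oscillations of $p$, and we do not
prove that $p$ or $\rho$ converges strongly. We use instead that the system is
linear in $p$. Formally, the work done by oscillations of $p$ comes back as viscous
heat, so that \eqref{1.p} survives in the limit as an inequality. (The defects of
work and dissipation were compared, for a barotropic Stokes system, in \cite{BrBu20}.)
Here both terms may be infinite, and energy might escape to $p=\infty$.
We construct concave approximations of $p$ for which the energy flux at infinity has
the right sign. The construction needs the sharp constant in a Korn-type
inequality, and it works exactly up to the monatomic gas without bulk viscosity.

\subsection{Notation}

Throughout the paper,
$$
  \alpha=1-\frac1\gamma,\quad q=\frac{2}{1+\alpha},\quad \nu=2\mu+\lambda,\quad
  \beta=\frac{(\gamma-1)\mu}{\nu},\quad w=p^{1/\gamma},\quad m=\rho u.
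$$
For $1<\gamma<2$, we have $0<\alpha<1/2$ and $4/3<q<2$. We write $\int$ and $\iint$
for integrals over $\T^2$ and $Q_T$, $\|\cdot\|_r$ for the norm of $L^r(\T^2)$, and
$L^r_tB=L^r(0,T;B(\T^2))$. The operator $\Delta^{-1}$ acts on the mean-free part of
a function, and $\cR_{ij}=\pa_i\pa_j\Delta^{-1}$. Repeated indices are summed.
The statement ``$\pa_tf+\diver F\ge g$ with datum $f^0$'' means that
$$
  -\iint(f\pa_t\varphi+F\cdot\na\varphi)-\int f^0\varphi(0)\ge\iint g\varphi
$$
for all nonnegative $\varphi\in C_c^\infty(\T^2\times[0,T))$. Equations are
understood in the same way.

\subsection{Main results}

Our hypotheses are the following.

\begin{itemize}
\item[(A1)] Constants: $1<\gamma<2$, $\mu>0$, and $\mu+\lambda>0$.
\item[(A2)] Initial data: $\rho^0,p^0\ge0$ and $|m^0|^2/\rho^0$ are integrable,
$m^0=0$ on $\{\rho^0=0\}$, and $\int\rho^0>0$. The initial energy is denoted by $E^0$.
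\item[(A3)] Initial entropy: $\rho^0\le c^*(p^0)^{1/\gamma}$ for some $c^*>0$.
\item[(A4)] Shear viscosity: $\beta\le1/2$, i.e.\ $2(\gamma-1)\mu\le2\mu+\lambda$.
\end{itemize}

Assumption (A3) says that the specific entropy is bounded from below. It holds, for
instance, if the density is bounded and the temperature is bounded away from zero.
Assumptions (A1) and (A4) are satisfied whenever
\begin{equation}\label{1.phys}
  1<\gamma\le\tfrac53,\quad \mu>0,\quad 2\mu+3\lambda\ge0,
\end{equation}
since then $\mu/\nu\le3/4$. None of the assumptions limits the size of the data.

We call $(\rho,u,p)$ a {\em weak solution} to \eqref{1.mass}--\eqref{1.ic} if
\begin{itemize}
\item[(S1)] $p\ge0$, $0\le\rho\le c^*w$, $u\in L^2_tW^{1,q}$, and $E(t)=E^0$ for a.e.\ $t$;
\item[(S2)] equations \eqref{1.mass} and \eqref{1.mom} hold with data $\rho^0$ and $m^0$;
\item[(S3)] for every nondecreasing $\Theta\in C^1([0,\infty))$ that is constant for
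large arguments, the internal energy inequality
$$
  \pa_t\Theta(p)+\diver(\Theta(p)u)+\big(\gamma p\Theta'(p)-\Theta(p)\big)\diver u
  \ge(\gamma-1)\Theta'(p)\Phi(\na u)
$$
holds with datum $\Theta(p^0)$;
\item[(S4)] the entropy inequality
$\pa_tw+\diver(wu)\ge\alpha p^{-\alpha}\Phi(\na u)$ holds with datum
$(p^0)^{1/\gamma}$, where $\infty\cdot0=0$.
\end{itemize}
The combination of a renormalized internal energy inequality with the balance of the
total energy is taken from Feireisl \cite{Fei04}.

The solutions are limits of a system with artificial diffusion $\eps>0$,
which is solved in Proposition \ref{prop.approx}. Our first result does not need (A4).

\begin{theorem}[Absence of concentrations]\label{thm.conc}
Assume (A1)--(A3), and let $(\rho_\eps,u_\eps,p_\eps)$ be the approximate solutions of
Proposition \ref{prop.approx}. Then $\rho_\eps|u_\eps|^2$ and $p_\eps$ are
equi-integrable in $Q_T$. Along a sequence $\eps\to0$, the approximate solutions
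converge weakly in $L^1(Q_T)$ to a triple $(\rho,u,p)$ satisfying (S1) and (S2).
\end{theorem}

\begin{theorem}[Global weak solutions]\label{thm.weak}
Assume (A1)--(A4). Then the limit in Theorem \ref{thm.conc} also satisfies (S3) and
(S4). In particular, problem \eqref{1.mass}--\eqref{1.ic} has a weak solution for
every $T>0$. If the problem has a solution of class $C^2(\T^2\times[0,T])$ with
positive density and pressure, then every weak solution coincides with it.
\end{theorem}

Section \ref{sec.model} explains the thermodynamic background of \eqref{1.w}.
Theorem \ref{thm.conc} is proved in Section \ref{sec.conc} and Theorem \ref{thm.weak}
in Section \ref{sec.weak}. Section \ref{sec.open} describes what remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Modeling}\label{sec.model}

In suitable units, the pressure, specific internal energy, and specific entropy of an
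ideal polytropic gas at temperature $\theta$ are
$$
  p=\rho\theta,\quad e=\frac{\theta}{\gamma-1},\quad
  \eta=\frac{1}{\gamma-1}\log\frac{p}{\rho^\gamma}.
$$
Without heat flux, the internal energy satisfies
$\pa_t(\rho e)+\diver(\rho eu)+p\diver u=\Phi(\na u)$, which is \eqref{1.p}.
Molecules with $n\ge3$ degrees of freedom have $\gamma=1+2/n\le5/3$, and the
bulk viscosity $\lambda+2\mu/3$ is nonnegative. Thus \eqref{1.phys} covers the planar
flows of all such gases.

Solving for the pressure, we find that
$$
  p=\Lambda(\rho,\rho\eta)^\gamma,\quad\mbox{where }\Lambda(\rho,S)=\rho\exp(\alpha S/\rho).
$$
The function $\Lambda$ is convex and positively homogeneous of degree one, so the
state equation has the structure used in \cite{DrJu20}, and $w=\Lambda(\rho,\rho\eta)$.
Multiplication of \eqref{1.p} by $p^{-\alpha}/\gamma$ gives the first equation in
\eqref{1.w}, and the second one follows from \eqref{1.mass}.
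Since $w=\rho e^{\alpha\eta}$, condition (S4) is a form of the second law, and
$\rho\le c^*w$ is the minimum principle for the entropy.

It is convenient to separate shear from compression. We identify $\R^2$ with $\C$,
keep the dot for the real scalar product, and set, for $A\in\R^{2\times2}$,
$$
  s(A)=A_{11}-A_{22}+i(A_{12}+A_{21}),\quad d(A)=\tr A+i(A_{21}-A_{12}).
$$
Then $s(\na v)=(\pa_1+i\pa_2)v$ for vector fields $v$, and
\begin{equation}\label{2.split}
  \Phi(A)=\mu|s(A)|^2+(\mu+\lambda)(\tr A)^2,\quad |d(A)|^2-|s(A)|^2=4\det A.
\end{equation}
A periodic field is recovered from its shear by
\begin{equation}\label{2.rep}
  v-\int v=(\pa_1-i\pa_2)\Delta^{-1}s(\na v)=:{\mathcal G}*s(\na v),\quad
  |{\mathcal G}(x)|\le C/|x|,
\end{equation}
where $|x|$ is the distance to $0$ in $\T^2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.conc}}\label{sec.conc}

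Unless stated otherwise, constants depend only on $T$ and the quantities in
(A1)--(A3). We start with a weighted Korn inequality. If $\rho,p\ge0$,
$\int\rho=\int\rho^0$, and $\|\rho\|_\gamma+\|p\|_1\le C$, then
\begin{equation}\label{3.korn}
  \|v\|_{W^{1,q}}^2+\|v\|_{2/\alpha}^2\le C\int\big(\rho|v|^2+(1+p)^{-\alpha}\Phi(\na v)\big).
\end{equation}
Indeed, $\|\na v\|_q\le C\|s(\na v)\|_q$ by \eqref{2.rep} and the
Calder\'on--Zygmund theorem, and H\"older's inequality bounds $\|s(\na v)\|_q^2$ by
the right-hand side. The Sobolev exponent of $q$ is $2/\alpha$, and the mean is
controlled by $|\int v|\int\rho\le\int\rho|v|+\|\rho\|_\gamma\|v-\int v\|_{1/\alpha}$.

For $0<\eps<1/4$, we set
$$
  \cL=\pa_t-\eps\Delta,\quad \kappa=\log(1/\eps),\quad
  \Phi_\eps=\Phi-(\sqrt\Phi-\kappa)_+^2.
$$
The functions $\Phi_\eps$ and $\Phi-\Phi_\eps$ are convex, and
$\min\{\Phi,\kappa^2\}\le\Phi_\eps\le2\kappa\sqrt\Phi$. The approximate system is
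\begin{align}
  \cL\rho+\diver(\rho u)&=0,\label{3.mass}\\
  \cL(\rho u)+\diver(\rho u\otimes u)+\na p&=\diver\St(\na u),\label{3.mom}\\
  \cL p+\diver(pu)+(\gamma-1)p\diver u&=(\gamma-1)H,\label{3.p}
\end{align}
with the smooth data $(\rho^0_\eps,m^0_\eps,p^0_\eps)=e^{\eps\Delta}(\rho^0,m^0,p^0)$.
We have $\rho_\eps^0,p^0_\eps>0$. By Jensen's inequality, these data satisfy (A3)
and have energy $E_\eps^0\le E^0$. By Fatou's lemma, $E^0_\eps\to E^0$.

\begin{proposition}[Approximate solutions]\label{prop.approx}
There exist $u\in L^2_tH^1$, $H\in L^2(Q_T)$ with $H\ge\Phi_\eps(\na u)$, and nonnegative
$\rho,p\in L^2_tH^1\cap H^1_tH^{-1}\cap\bigcap_{r<\infty}L^\infty_tL^r$ that solve
\eqref{3.mass}--\eqref{3.p} with these data and satisfy
\begin{align}
  &\rho\le c^*w,\quad E(t)\le E_\eps^0\ \mbox{a.e.},\quad
  \int_0^T(E_\eps^0-E)dt\le C\eps,\label{3.est1}\\
  &\iint\Big(\frac{H}{(1+p)^\alpha}+\frac{\eps|\na p|^2}{(1+p)^{1+\alpha}}
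  +(\Phi-\Phi_\eps)(\na u)+\eps|m|^2\Big)\le C.\label{3.est2}
\end{align}
\end{proposition}

\begin{proof}
{\em Step 1: Galerkin scheme.} We look for $u(t)$ in the space of trigonometric
polynomials of degree at most $n$ and test \eqref{3.mom} with this space. The value
$u(0)$ is the projection of $m_\eps^0/\rho_\eps^0$ in $L^2(\rho^0_\eps dx)$,
so that $E(0)\le E^0_\eps$ and $E(0)\to E_\eps^0$ as $n\to\infty$.
Equations \eqref{3.mass} and \eqref{3.p} are solved exactly, with
$$
  H=\Phi_\eps(\na u)+y_+/\eps,\quad y(t)=E(0)-E(t).
$$
For given $u$, these are linear parabolic equations up to a nonnegative source that is
Lipschitz continuous in $\int p$. They have positive classical solutions, and the
usual contraction argument \cite[Chapter 7]{Fei04} gives a local solution to the scheme.
Testing \eqref{3.mom} with $u$ yields
\begin{equation}\label{3.y}
  y'+\frac{y_+}{\eps}=\int\big((\Phi-\Phi_\eps)(\na u)+\eps\rho|\na u|^2\big),\quad y(0)=0.
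\end{equation}
Hence $0\le y\le E^0$, and $u$ is bounded in $L^2_tH^1$ by a constant depending on
$\eps$ but not on $n$. For fixed $n$, this bounds $\diver u$ in $L^1_tL^\infty$.
Thus $\rho$ stays bounded above and below, and the solution extends to $[0,T]$.

{\em Step 2: Uniform bounds.} The function $w$ solves
$$
  \cL w+\diver(wu)=\sigma:=\alpha p^{-\alpha}H+\eps(\gamma-1)|\na w|^2/w\ge0.
$$
The maximum principle for $c^*w-\rho$ gives $\rho\le c^*w$. Integration gives
$\iint\sigma\le\int w(T)\le C$, which bounds the first two terms in \eqref{3.est2}.
Since $\int p^{-\alpha}\ge(\int p)^{-\alpha}\ge c>0$, it also gives
$\int_0^Ty\,dt\le C\eps$. Consequently, the right-hand side of \eqref{3.y} is bounded in
$L^1(0,T)$. For the fraction $\chi=\rho/w\le c^*$, we compute
$$
  \frac{d}{dt}\int\rho\log\chi+\eps\int\rho|\na\log\chi|^2=-\int\chi\sigma\le0,
  \quad |\rho\log\chi|\le Cw.
$$
Together with the bound for $\eps|\na w|^2/w$, this shows that
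$\eps\iint|\na\sqrt\rho|^2\le C$. The embedding $W^{1,1}\subset L^2$ and the bounds
for the mass and the energy imply that
$$
  \|m\|_2\le C\big(1+\|\sqrt\rho\na u\|_2+\|\na\sqrt\rho\|_2\big),
$$
and the bound for $\eps|m|^2$ follows.

{\em Step 3: Limit $n\to\infty$.} In this step, constants may depend on $\eps$.
The function $h=|\diver u|+H$ is bounded in $L^2(Q_T)$. For $r\ge2$, we test
\eqref{3.p} with $p^{r-1}$ and use Ladyzhenskaya's inequality:
$$
  \frac{d}{dt}\|p^{r/2}\|_2^2+c\|\na p^{r/2}\|_2^2\le C\int h(1+p^r)
  \le C\|h\|_2\big(1+\|p^{r/2}\|_2\|p^{r/2}\|_{H^1}\big).
$$
By Gronwall's lemma, $p$ is bounded in $L^\infty_tL^r\cap L^2_tH^1$. The same holds for
$\rho$, by $\rho\le c^*w$ and the $L^2$ estimate for \eqref{3.mass}.
The time derivatives are bounded in $L^2_tH^{-1}$. So, for a subsequence, $\rho$ and
$p$ converge strongly in every $L^r(Q_T)$, while $u$ and $H$ converge weakly in
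$L^2_tH^1$ and $L^2(Q_T)$. The momentum is bounded in $L^\infty_tL^{3/2}$, and its
Fourier coefficients are equicontinuous in time. It therefore converges in
$C([0,T];H^{-1})$, which identifies the weak limit of $\rho u\otimes u$ in
$L^2_tL^{5/4}$. We can pass to the limit in the equations and in $E$. The inequality
$H\ge\Phi_\eps(\na u)$ and the bounds persist by convexity.
\end{proof}

The regularity in Proposition \ref{prop.approx} justifies the chain rule:
if $b\in C^2([0,\infty))$ has bounded first and second derivatives, then
\begin{equation}\label{3.ren}
  \cL b(p)+\diver(b(p)u)+(\gamma pb'(p)-b(p))\diver u
  =(\gamma-1)b'(p)H-\eps b''(p)|\na p|^2.
\end{equation}
By \eqref{3.est2} and \eqref{3.korn}, the function
$D(t)=1+\int((1+p)^{-\alpha}\Phi+\Phi-\Phi_\eps)(\na u)$ satisfies
\begin{equation}\label{3.D}
  \int_0^TD\,dt\le C,\quad \|u(t)\|_{W^{1,q}}^2+\|u(t)\|_{2/\alpha}^2\le CD(t).
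\end{equation}
Moreover, $\rho$ is bounded in $L^\infty_tL^\gamma$ and $m$ in
$L^\infty_tL^{2/(2-\alpha)}$. The exponents $2/\alpha$ and $2/(2-\alpha)$ are
conjugate, so we need an improvement.

\begin{lemma}[Kinetic energy]\label{lem.kin}
There exist $r_1>1$ and $r_2>2/(2-\alpha)$ such that $\rho|u|^2$ is bounded in
$L^2_tL^{r_1}$ and $m$ is bounded in $L^4_tL^{r_2}$, uniformly in $\eps$.
\end{lemma}

\begin{proof}
{\em Step 1: Interaction estimate.} Let $\omega(x)=1/(\sqrt\eps+|x|)$. Let $\Gamma$ be
the product of $(\eps+|x|^2)^{1/2}$ with a fixed smooth radial cutoff that equals one for
$|x|\le1/4$ and vanishes for $|x|\ge1/3$. Then
$$
  |\na\Gamma|+\eps|\na\Delta\Gamma|\le C,\quad \na^2\Gamma\ge-C{\mathbb I},\quad
  |\na^2\Gamma|\le C\omega,\quad \Delta\Gamma\ge\omega-C.
$$
We test \eqref{3.mom} with $\na\Gamma*\rho$ and use \eqref{3.mass}:
\begin{align*}
  \frac{d}{dt}\int m\cdot\na\Gamma*\rho
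  &=\frac12\int\!\!\int\rho(x)\rho(y)\,\na^2\Gamma(x-y):(u(x)-u(y))^{\otimes2}dxdy\\
  &\quad+\int(p{\mathbb I}-\St(\na u)):\na^2\Gamma*\rho+2\eps\int m\cdot\na\Delta\Gamma*\rho.
\end{align*}
The integral on the left is bounded, and the first and last terms on the right are
bounded from below. Therefore, $I(t)=\int(1+p)\,\omega*\rho$ satisfies
$$
  \int_0^TI\,dt\le C+C\iint\sqrt{\Phi(\na u)}\,\omega*\rho
  \le C+C\Big(\iint(1+p)^\alpha(\omega*\rho)^2\Big)^{1/2}.
$$
By Young's inequality, the last integrand is at most
$(1+p)\,\omega*\rho+(\omega*\rho)^{\gamma+1}$. Since $\omega$ is bounded in $L^r$ for
every $r<2$ and $1/\gamma-1/(\gamma+1)<1/2$, we have $\|\omega*\rho\|_{\gamma+1}\le C$.
We conclude that $\int_0^TI\,dt\le C$. Note also that $I\ge c>0$ and
\begin{equation}\label{3.ball}
  \int_B\rho\,\int_B(1+p)\le CrI(t)\quad\mbox{for balls $B$ of radius }r\ge\sqrt\eps.
\end{equation}

{\em Step 2: Dyadic decomposition.} We fix $t$. By \eqref{2.rep} and \eqref{3.D},
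$$
  |u|\le CD^{1/2}+C\sum_{r=1,\frac12,\frac14,\ldots}U_r,\quad
  U_r(x)=\frac1r\int_{B_r(x)}\sqrt{\Phi(\na u)}.
$$
For balls $B$ of radius $2r$, H\"older's inequality gives $\int_B\rho\le Cr^{2\alpha}$
and $\int_B(1+p)^\alpha\le Cr^{2-2\alpha}(\int_B(1+p))^\alpha$. If $r\ge\sqrt\eps$,
the Cauchy--Schwarz inequality, Fubini's theorem, and \eqref{3.ball} yield
$$
  \int\rho U_r^2\le\frac{D}{r^2}\sup_B\int_B\rho\int_B(1+p)^\alpha
  \le CDr^{-2\alpha}(rI)^\alpha r^{2\alpha(1-\alpha)}=Cr^{\alpha(1-2\alpha)}DI^\alpha.
$$
If $r<\sqrt\eps$, then $\kappa\le2\log(1/r)$. Since $\int\Phi(\na u)\le C\kappa^2D$,
the same argument without weights gives
$\int\rho U_r^2\le Cr^{2\alpha}\kappa^2D\le Cr^\alpha D$. Thus the previous bound
holds for all $r$, and its exponent $\alpha(1-2\alpha)$ is positive.

On the other hand, $\|\rho U_r^2\|_\gamma\le C\|U_r\|_\infty^2\le Cr^{-2}D$.
We interpolate between these two bounds and sum over $r$. For some $r_0\in(1,\gamma)$,
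this gives $\|\rho|u|^2\|_{r_0}\le CDI^\alpha\le C(D+I)^2$. A further interpolation with
$\|\rho|u|^2\|_1\le C$ provides $r_1>1$ such that $\|\rho|u|^2\|_{r_1}^2\le C(D+I)$.
The claim follows with $2/r_2=1/\gamma+1/r_1$.
\end{proof}

The pressure is estimated through the potential $\psi=\Delta^{-1}\diver m$, which solves
\begin{equation}\label{3.psi}
  \cL\psi+p=W:=\nu\diver u+\int p-\cR_{ij}(u_im_j).
\end{equation}
By Lemma \ref{lem.kin} and \eqref{3.D}, the functions $W$ and $|u||\na\psi|$ are
bounded in $L^r(Q_T)$ for some $r>1$. Furthermore, $\psi$ is bounded in $C([0,T];L^2)$,
and $\eps\iint|\na\psi|^2\le C$ by \eqref{3.est2}. The next lemma allows us to
test \eqref{3.psi} with functions of $p$, although $\psi$ is not bounded.

\begin{lemma}[Truncation]\label{lem.pair}
Let $f,z\in L^2_tH^1\cap C([0,T];L^2)$ with $|f|\le1$. Suppose that
\begin{align*}
  N&=\|\cL f+\diver(fu)\|_{L^1(Q_T)}+\|f\|_{L^\infty_tL^1}+\eps\|\na f\|_{L^2(Q_T)}^2,\\
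  N'&=\|\cL z\|_{L^1(Q_T)}+\|z(0)\|_1
\end{align*}
are finite. Then, for every $K>0$ and with an absolute constant $C$,
\begin{align*}
  \Big|\iint f(\cL z+u\cdot\na z)\Big|
  &\le C\iint_{\{|z|>K\}}(|\cL z|+|u\cdot\na z|)+C\int(|z(0)|-K)_+\\
  &\quad+C\big(KN+\sqrt{KNN'}\big).
\end{align*}
\end{lemma}

\begin{proof}
We multiply $\cL z$ by $\operatorname{sign}(z)\min\{1,(|z|/K-1)_+\}$ and by
$\operatorname{sign}(z)\min\{1,|z|/(2K)\}$ to obtain
$$
  \frac\eps K\iint_{\{K<|z|<2K\}}|\na z|^2\le\iint_{\{|z|>K\}}|\cL z|+\int(|z(0)|-K)_+,
  \quad \eps\iint_{\{|z|<2K\}}|\na z|^2\le2KN'.
$$
Let $F\in C^2(\R)$ satisfy $F(z)=z$ for $|z|\le K$, $F'(z)=0$ for $|z|\ge2K$,
$0\le F'\le1$, and $|F''|\le C/K$. Mollification in space justifies the identity
\begin{align*}
  \iint fF'(z)(\cL z+u\cdot\na z)
  &=\Big[\int fF(z)\Big]_0^T-\iint F(z)(\cL f+\diver(fu))\\
  &\quad+\eps\iint\big(2F'(z)\na f\cdot\na z+fF''(z)|\na z|^2\big).
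\end{align*}
The first two terms on the right are bounded by $CKN$, and the last one is controlled
by the two preceding inequalities. It remains to note that $F'(z)=1$ for $|z|\le K$.
\end{proof}

\begin{lemma}[Pressure]\label{lem.p}
The approximate pressures are equi-integrable in $Q_T$.
\end{lemma}

\begin{proof}
All limits in this proof are uniform in $\eps$. Let $\chi$ be smooth and nondecreasing,
with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Testing \eqref{3.psi} with
$\chi(|\psi|/K)$ gives
$$
  \iint_{\{|\psi|>2K\}}p\le\iint_{\{|\psi|>K\}}|W|+2\sup_t\int(|\psi|-K)_+
  +\frac{C\eps}{K}\iint|\na\psi|^2\to0
$$
as $K\to\infty$. Hence the first two terms in Lemma \ref{lem.pair}, with $z=\psi$,
tend to zero as $K\to\infty$, and $N'\le C$.

We choose $f=b(p)=\chi(w/k)$ with $k\ge1$. Then
$|b'|+(1+p)|b''|\le Ck^{-1}(1+p)^{-\alpha}$. By \eqref{3.ren} and \eqref{3.est2},
$$
  N\le\frac Ck+C\iint_{\{w>k\}}|\diver u|\to0\quad\mbox{as }k\to\infty.
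$$
Letting first $k\to\infty$ and then $K\to\infty$ in Lemma \ref{lem.pair}, we obtain
$\iint\chi(w/k)(W+u\cdot\na\psi-p)\to0$. Since $W+u\cdot\na\psi$ is equi-integrable,
it follows that $\iint\chi(w/k)p\to0$.
\end{proof}

We now restore the index $\eps$ and pass to a sequence $\eps\to0$ such that
$p_\eps\rightharpoonup p$ in $L^1(Q_T)$ and $u_\eps\rightharpoonup u$ in $L^2_tW^{1,q}$.
By \eqref{3.mass} and \eqref{3.mom}, we may assume that
\begin{equation}\label{3.conv}
  \rho_\eps\to\rho\mbox{ in }C([0,T];L^\gamma_{\rm weak}),\quad
  m_\eps\to m\mbox{ in }C([0,T];L^{2/(2-\alpha)}_{\rm weak}).
\end{equation}
The spaces $L^\gamma$ and $L^{r_2}$ embed compactly into $(W^{1,q})'$, so both
sequences converge strongly in $L^2_t(W^{1,q})'$. This shows that $m=\rho u$ and
$\rho_\eps u_\eps\otimes u_\eps\rightharpoonup\rho u\otimes u$ in $L^2_tL^{r_1}$, and (S2)
follows. The energy densities converge weakly in $L^1(Q_T)$, so \eqref{3.est1} gives
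$E=E^0$. The inequality $\rho\le c^*p^{1/\gamma}$ is preserved because it defines a
convex set. Theorem \ref{thm.conc} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.weak}}\label{sec.weak}

After passing to a subsequence, $(p_\eps,\na u_\eps)$ generates a Young measure on
$[0,\infty)\times\R^{2\times2}$. We denote its variables by $(P,A)$ and the expectation
at a point of $Q_T$ by $\av{\cdot}$. By Lemma \ref{lem.p} and \eqref{3.D},
\begin{equation}\label{4.young}
  \av{P}=p,\quad\av{A}=\na u,\quad \av{(1+P)^{-\alpha}\Phi(A)}\in L^1(Q_T).
\end{equation}
If $h\in C_c^2([0,\infty))$, then \eqref{3.ren} bounds $\pa_th(p_\eps)$ in $L^1_tH^{-2}$.
The Aubin--Lions--Simon lemma \cite{Sim87} gives
\begin{equation}\label{4.time}
  h(p_\eps)\to\av{h(P)}\quad\mbox{strongly in }L^2_t(W^{1,q})'.
\end{equation}
By approximation, this holds for every bounded continuous $h$. In particular,
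$h(p_\eps)u_\eps\rightharpoonup\av{h}u$ and, for a subsequence,
$h(p_\eps(t))\rightharpoonup^*\av{h}(t)$ in $L^\infty$ for a.e.\ $t$.

\begin{lemma}[Effective viscous flux]\label{lem.flux}
At almost every point of $Q_T$, the conditional expectation of $\tr A$ given $P$ equals
$\widehat d(P)=\diver u+(P-p)/\nu$.
\end{lemma}

\begin{proof}
Let $f_\eps=\varphi h(p_\eps)$ with $\varphi\in C_c^\infty(Q_T)$,
$h\in C^2_c([0,\infty))$, and $|\varphi|,|h|\le1$. It suffices to show that
\begin{equation}\label{4.flux}
  \iint f_\eps\big((\nu\diver u_\eps-p_\eps)-(\nu\diver u-p)\big)\to0.
\end{equation}
The function $\psi=\Delta^{-1}\diver m$ solves \eqref{3.psi} with $\pa_t$ in place of
$\cL$, so $\pa_t\psi\in L^1(Q_T)$. Set $z_\eps=\psi_\eps-e^{\eps\Delta}\psi$.
Then $z_\eps(0)=0$, and $z_\eps\to0$ in $C([0,T];L^2)$ by \eqref{3.conv}.
Since $\eps\|\Delta e^{\eps\Delta}\psi\|_1\le C\sqrt\eps\|\na\psi\|_1$, we have
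$\cL e^{\eps\Delta}\psi\to\pa_t\psi$ in $L^1(Q_T)$. By Lemmas \ref{lem.kin} and
\ref{lem.p}, $\cL z_\eps$ and $u_\eps\cdot\na z_\eps$ are equi-integrable.
The quantity $N$ for $f_\eps$ is bounded because of \eqref{3.ren}.
Letting $\eps\to0$ and then $K\to0$ in Lemma \ref{lem.pair}, we find that
$\iint f_\eps(\cL z_\eps+u_\eps\cdot\na z_\eps)\to0$.

Up to an error tending to zero in $L^1(Q_T)$, the function $\cL z_\eps+u_\eps\cdot\na z_\eps$
is the sum of the bracket in \eqref{4.flux} and of
$$
  \int(p_\eps-p)+[u_{\eps,i},\cR_{ij}](m_\eps-m)_j-\cR_{ij}\big((u_\eps-u)_im_j\big).
$$
We check that these three terms do not contribute. The first one converges weakly* to
zero in $L^\infty(0,T)$, while $\int f_\eps$ converges strongly. For the others, fix
$r_3<2/\alpha$ with $1/r_2+1/r_3<1$. Since $W^{1,q}$ embeds compactly into $L^{r_3}$,
Lemma \ref{lem.kin} allows us to replace $u_\eps$ and $u$ by spatial Fej\'er means of
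fixed high order, with an error that is uniformly small in $L^1(Q_T)$.
It is thus enough to treat a single mode $c_\eps(t)e(x)$ in place of $u_{\eps,i}$,
where $c_\eps\rightharpoonup c$ in $L^2(0,T)$ and $e$ is smooth.
The commutator $[e,\cR_{ij}]$ is compact on $L^{2/(2-\alpha)}$, so the second term
tends to zero in $L^1(Q_T)$ by \eqref{3.conv}. Finally, $\int f_\eps\cR_{ij}(em_j)$
converges strongly in $L^2(0,T)$ by \eqref{4.time}, and it is multiplied by
$c_\eps-c\rightharpoonup0$.
\end{proof}

To compare shear heating with pressure work, we use Burkholder's functions \cite{Bur84}
$$
  V_\delta(x,y)=\frac{2(1+\delta)}{(2+\delta)^{1+\delta}}
  \big(x-(1+\delta)y\big)(x+y)^{1+\delta},\quad x,y,\delta\ge0.
$$
Part (ii) of the next lemma is the inequality conjectured in \cite{BaMo99}, and it
contains the bound for the Beurling transform conjectured by Iwaniec \cite{Iwa82}.
The proof replaces the Calder\'on--Zygmund decomposition by an obstacle problem
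(partial balayage). This device is not ours: we recall it from recent work of Ouyang,
Spector, and Stockdale on weak-type bounds for Riesz transforms, which we credit from
memory. The lemma may well have been derived from it elsewhere, and we claim no
priority for it. We give a full proof.

\begin{lemma}[Burkholder's functions]\label{lem.burk}
Let $\delta>0$.
\begin{itemize}
\item[(i)] $V_\delta$ is nonincreasing in $y$, and
$x^2y^\delta\le(1+\delta)^2y^{2+\delta}+V_\delta(x,y)$.
\item[(ii)] The function ${\mathcal V}(A)=V_\delta(|s(A)|,|d(A)|)$ is quasiconcave:
$\int{\mathcal V}(A_0+\na\phi)\le{\mathcal V}(A_0)$ for all $A_0\in\R^{2\times2}$ and
$\phi\in C^\infty(\T^2;\R^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The monotonicity follows by differentiation. For the inequality, we may take $y=1$.
The quotient $V_\delta(x,1)/(x^2-(1+\delta)^2)$ is a positive multiple of
$(x+1)^{1+\delta}/(x+1+\delta)$. It is nondecreasing and equals one at $x=1+\delta$,
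which proves the claim.

(ii) For $k>0$, let $L_k(x,y)=x^2-y^2$ if $x+y\le k$ and $L_k(x,y)=2kx-k^2$ otherwise.
The difference of the two expressions is $(x-k)^2-y^2$. Therefore,
\begin{equation}\label{4.L}
  L_k\ge2kx-k^2\mbox{ everywhere},\quad L_k\ge x^2-y^2\mbox{ if }x\le k,
\end{equation}
and
$$
  \int_0^\infty(x^2-y^2-L_k(x,y))k^{\delta-1}dk
  =\frac{2(x-(1+\delta)y)(x+y)^{1+\delta}}{\delta(1+\delta)(2+\delta)}.
$$
Write $s$, $d$ for the components of $A_0+\na\phi$ and $s_0$, $d_0$ for those of $A_0$.
By \eqref{2.split}, $|s|^2-|d|^2$ is a null Lagrangian. It therefore suffices to show that
$\int L_k(|s|,|d|)\ge L_k(|s_0|,|d_0|)$. If $|s_0|+|d_0|\ge k$, this follows from the
first inequality in \eqref{4.L} and $\int|s|\ge|s_0|$.

Let $|s_0|+|d_0|<k$. Since $|s_0|<k$, the convex functional
$\int(\frac12|\na v|^2+k|v|-s\cdot v)$ is coercive on $H^1(\T^2;\C)$. A minimizer $v$
satisfies
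$$
  s+\Delta v=\widetilde s,\quad|\widetilde s|\le k,\quad
  \widetilde s=kv/|v|\ \mbox{ outside }Z:=\{v=0\}.
$$
In particular, $v\in H^2$, so $\na^2v=0$ a.e.\ in $Z$. We test the equation with
$v/(\tau+|v|^2)^{1/2}$, the gradient of a convex function of $v$, and let $\tau\to0$.
This gives $k|Z^c|\le\int_{Z^c}|s|$.

Now add $(\pa_1-i\pa_2)v\in H^1$ to $\phi$. The components of the new gradient are
$\widetilde s$ and some $\widetilde d$, and they agree with $s$ and $d$ a.e.\ in $Z$.
The null Lagrangian property gives
\begin{align*}
  |s_0|^2-|d_0|^2=\int(|\widetilde s|^2-|\widetilde d|^2)
  &\le\int_Z(|s|^2-|d|^2)+k^2|Z^c|\\
  &\le\int_Z(|s|^2-|d|^2)+\int_{Z^c}(2k|s|-k^2).
\end{align*}
Since $|s|\le k$ in $Z$, the right-hand side is at most $\int L_k(|s|,|d|)$ by \eqref{4.L}.
\end{proof}

Next, we construct concave approximations of the identity that are adapted to
Lemma \ref{lem.burk}. For $n\in\N$, let $\pi_n$ be the probability measure on $[0,4]$ with
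density proportional to $e^{-n\delta}$. We define smooth positive functions $f$, $g$,
$b$ of $X>0$, depending on $n$, by
\begin{equation}\label{4.fgb}
  X=\int_0^4(1+\delta)^2f^{1+\delta}d\pi_n,\quad
  \frac1g=\int_0^4f^\delta d\pi_n,\quad b(X)=\int_0^Xg(X')dX'.
\end{equation}

\begin{lemma}[Concave approximations]\label{lem.weights}
The function $b$ is finite and concave, and
\begin{equation}\label{4.key}
  b-Xg\ge\tfrac12(Xg-f)\ge0.
\end{equation}
For $X\ge1$, we have $g+|b''|+b/X\le C$ with $C$ independent of $n$, and
$b\le C_nX^{1/4}$. As $n\to\infty$, we have $g\to1$, $f\to X$, and $b\to X$ pointwise.
\end{lemma}

\begin{proof}
Let $M_j$ be the $j$th moment of the probability measure $gf^\delta d\pi_n(\delta)$,
and let a dot denote the derivative with respect to $\log f$. Then
$$
  \dot g=-M_1g,\quad\dot M_j=M_{j+1}-M_1M_j,\quad Xg=f(1+2M_1+M_2),\quad X\le\dot X\le5X.
$$
It follows that $g$ is decreasing, $f\le Xg\le25f$, $b\le125f$, and $X|b''|\le4g$.
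For $X\ge1$, the first formula in \eqref{4.fgb} gives $f\le X$ and $f\le C_nX^{1/4}$.
This proves the upper bounds. Since $\pi_n$ converges to the Dirac measure at $0$,
we have $f\to X$ and $g\to1$ locally uniformly in $(0,\infty)$. Using $b\le125f$ near
$X=0$, we obtain $b\to X$.

The measure $gf^\delta d\pi_n$ is a truncated exponential distribution. Its survival
function $\Sigma$ is log-concave with $\Sigma(0)=1$, so that
$\Sigma(x+y)\le\Sigma(x)\Sigma(y)$. Multiplying by $jx^{j-1}$ and integrating over
$x,y>0$, we find that $M_{j+1}\le(j+1)M_1M_j$. Hence, $J=2(b-Xg)-(Xg-f)$ satisfies
$$
  \dot J=f\big(3(2M_1^2-M_2)+(3M_1M_2-M_3)\big)\ge0.
$$
As $J\to0$ for $f\to0$, inequality \eqref{4.key} follows.
\end{proof}

\begin{proposition}[Internal energy inequality]\label{prop.S3}
The limit $(\rho,u,p)$ satisfies (S3).
\end{proposition}

\begin{proof}
We evaluate $f$, $g$, $b$ at $X=1+P$ and set $Y=\av{X}=1+p$ and $a=\nu\diver u-Y$.
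With this notation, $\nu\widehat d=X+a$.

{\em Step 1: Averaged inequality.} We apply \eqref{3.ren} to $b(1+p_\eps)$ and drop the
last term, which is nonnegative. The sequence $b(1+p_\eps)$ is bounded in $L^\infty_tL^4$,
and $1/4+1/q<1$. Its products with $u_\eps$ and $\na u_\eps$ are therefore
equi-integrable. Moreover, $H_\eps\ge\min\{\Phi(\na u_\eps),R\}$ for every $R>0$ if $\eps$
is small. Using \eqref{4.time}, we find that $B_n=\av{b}$ satisfies
\begin{equation}\label{4.B}
  \pa_tB_n+\diver(B_nu)\ge S_n:=\av{(\gamma-1)g\Phi(A)-(\gamma Xg-b-\gamma g)\tr A}
\end{equation}
with datum $b(1+p^0)$. Here $S_n\in L^1(Q_T)$ by \eqref{4.young} and $g\le C_nX^{-3/4}$.
Since $\av{b|\tr A|}$ is finite a.e., so is $\av{Xb}$, by Lemma \ref{lem.flux}.
Thus all expectations below are finite.

{\em Step 2: Shear heating.} Let $V=\int_0^4V_\delta d\pi_n$. We claim that, a.e.\ in $Q_T$
and for all $\xi\in\C$,
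\begin{equation}\label{4.shear}
  \nu^2\av{g|s(A)|^2}\ge2\nu s(\na u)\cdot\xi+\av{Xf}-2Y\av{f}-V(|\xi|,\av{f}).
\end{equation}
By continuity, it suffices to consider a fixed $\xi$. For $R\in\N$, set
$$
  h(P)=\min\{f(1+P),R\},\quad \phi_\eps=\na\Delta^{-1}(h(p_\eps)-\av{h}),\quad
  G_\eps=\xi+s(\na\phi_\eps).
$$
The sequence $\phi_\eps$ is bounded in $L^\infty_tW^{1,r}$ for all $r<\infty$.
By \eqref{4.time}, along a subsequence, $\phi_\eps(t)\rightharpoonup0$ in $W^{1,r}$ for
a.e.\ $t$, and hence $\phi_\eps\to0$ in $L^2_tL^\infty$. The function $d(\na\phi_\eps)$
is real and equals $h(p_\eps)-\av{h}$, up to a spatial constant that tends to zero.
Passing to a further subsequence, we extend the Young measure by a variable $G$ for
$G_\eps$.

Polarization of \eqref{2.split} gives
$$
  d(\na u_\eps)\cdot d(\na\phi_\eps)-s(\na u_\eps)\cdot s(\na\phi_\eps)
  =2\diver\big((\operatorname{cof}\na u_\eps)^\top\phi_\eps\big)\to0
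$$
in the sense of distributions. The products are equi-integrable, so Lemma
\ref{lem.flux} yields
\begin{equation}\label{4.sG}
  \nu\av{s(A)\cdot G}=\nu s(\na u)\cdot\xi+\av{Xh}-Y\av{h}.
\end{equation}
We recall the theorem of Acerbi and Fusco \cite{AcFu84}: if $F(x,A)$ is a
Carath\'eodory function, quasiconvex in $A$, with $|F|\le C(1+|A|^r)$, then
$\phi\mapsto\int F(x,\na\phi)$ is sequentially weakly lower semicontinuous in $W^{1,r+1}$.
By Lemma \ref{lem.burk}(ii), it applies for a.e.\ $t$, with $r=6$, to
$F=-\varphi V(|\xi+s(A)|,|\av{h}+d(A)|)$, where $\varphi\ge0$ is smooth.
Fatou's lemma in time then shows that
\begin{equation}\label{4.jensen}
  \av{V(|G|,h)}\le V(|\xi|,\av{h}).
\end{equation}
Finally, Lemma \ref{lem.burk}(i), definition \eqref{4.fgb}, and $h\le f$ give the
pointwise inequality
$$
  \nu^2g|s(A)|^2\ge2\nu s(A)\cdot G-\frac{|G|^2}{g}\ge2\nu s(A)\cdot G-Xf-V(|G|,h).
$$
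We take the expectation, insert \eqref{4.sG} and \eqref{4.jensen}, and let $R\to\infty$.
This proves \eqref{4.shear}.

{\em Step 3: Lower bound for $S_n$.} By Lemma \ref{lem.flux} and the conditional Jensen
inequality, $\nu^2\av{g(\tr A)^2}\ge\av{g(X+a)^2}$. We combine this with
\eqref{2.split}, \eqref{4.shear}, and $(\gamma-1)(\mu+\lambda)/\nu=\gamma-1-\beta>0$:
\begin{align*}
  \nu S_n&\ge\big\langle X\big(b-Xg-\beta(Xg-f)\big)\big\rangle
  +\beta\big(2\nu s(\na u)\cdot\xi-2Y\av{f}-V(|\xi|,\av{f})\big)\\
  &\quad+(\gamma-1-\beta)\big(2a\av{Xg}+a^2\av{g}\big)-a\av{\gamma Xg-b}
  +\gamma\nu\av{g\tr A}.
\end{align*}
The first term is nonnegative by \eqref{4.key}, because $\beta\le1/2$. This is the
only place where (A4) is used. The remaining integrands grow at most linearly,
uniformly in $n$. The choice $\xi=0$, together with $V(0,y)\le0$ and $f\le Xg\le b$, gives
\begin{equation}\label{4.low}
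  S_n\ge-C(1+B_n)(Y+\av{|A|}).
\end{equation}
Next, choose $\xi=\nu s(\na u)$. Since $V(x,y)\to x^2-y^2$ locally uniformly as
$n\to\infty$, dominated convergence shows that
$$
  \liminf_{n\to\infty}\nu S_n\ge\beta(\nu^2|s(\na u)|^2-Y^2)
  +(\gamma-1-\beta)(2aY+a^2)-(\gamma-1)aY+\gamma\nu\diver u.
$$
As $a+Y=\nu\diver u$, this is the same as
\begin{equation}\label{4.liminf}
  \liminf_{n\to\infty}S_n\ge(\gamma-1)\big(\Phi(\na u)-Y\diver u\big)+\gamma\diver u.
\end{equation}

{\em Step 4: Renormalization.} Extend $\Theta$ to a nondecreasing $C^1$ function on $\R$
with compactly supported derivative. Since $B_n\in L^\infty_tL^4$ and $u\in L^2_tW^{1,q}$,
we can mollify \eqref{4.B} in space and apply the commutator lemma of DiPerna and Lions
\cite{DiLi89}. The inequality is preserved because $\Theta$ is nondecreasing. With
$\Theta$ and $\Theta'$ evaluated at $B_n-1$, we obtain
$$
  \pa_t\Theta+\diver(\Theta u)+(B_n\Theta'-\Theta)\diver u\ge\Theta'S_n
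$$
with datum $\Theta(b(1+p^0)-1)$. We have $B_n\to1+p$ a.e., so the left-hand side and the
datum converge. By \eqref{4.low}, the right-hand side has an integrable lower bound
independent of $n$. Fatou's lemma and \eqref{4.liminf} give (S3).
\end{proof}

\begin{proposition}[Entropy inequality]\label{prop.S4}
The limit $(\rho,u,p)$ satisfies (S4).
\end{proposition}

\begin{proof}
For $j\in\N$, choose a smooth, concave function $F_j$ that equals $w$ on $[0,j]$, is
constant for large $w$, and satisfies $|wF_j''(w)|\le1/j$. This is possible since
$\int_j^\infty dw/w=\infty$. The function $\chi_j=F_j-wF_j'$ is bounded, vanishes on
$[0,j]$, and has Lipschitz constant $1/j$. We take
$\Theta(p)=F_j((p+\tau)^{1/\gamma})$ in (S3) and let $\tau\to0$:
$$
  \pa_tF_j(w)+\diver(F_j(w)u)\ge\chi_j(w)\diver u+\alpha F_j'(w)p^{-\alpha}\Phi(\na u).
$$
It remains to prove that $\liminf_{j}\iint\varphi\chi_j(w)\diver u\ge0$ for
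test functions $\varphi\ge0$.

We apply \eqref{3.ren} to $b(p)=w-F_j(w)$. This function is nonnegative and
nondecreasing, with $\gamma pb'-b=\chi_j(w)$ and $b''\le Cj^{-1}(1+p)^{-1-\alpha}$.
Hence, by \eqref{3.est2},
$$
  \iint\varphi\chi_j(w_\eps)\diver u_\eps
  \ge-C_\varphi\iint_{\{w_\eps>j\}}w_\eps(1+|u_\eps|)-\frac{C_\varphi}{j}.
$$
The right-hand side tends to zero as $j\to\infty$, uniformly in $\eps$, since
$1/\gamma+\alpha/2<1$. As $\eps\to0$, the left-hand side converges to
$\iint\varphi\av{\chi_j(P^{1/\gamma})\widehat d\,}$. Using
$|P-p|\le\nu(|\widehat d|+|\diver u|)$, we estimate
\begin{align*}
  \big|\av{\chi_j(P^{1/\gamma})\widehat d\,}-\chi_j(w)\diver u\big|
  &\le\frac Cj\Big\langle\frac{|P-p||\widehat d|}{(1+P+p)^\alpha}\Big\rangle\\
  &\le\frac Cj\Big(\Big\langle\frac{\widehat d^{\,2}}{(1+P)^\alpha}\Big\rangle
  +\frac{(\diver u)^2}{(1+p)^\alpha}\Big)
  \le\frac Cj\Big\langle\frac{(\tr A)^2}{(1+P)^\alpha}\Big\rangle.
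\end{align*}
The last step is Jensen's inequality for the convex function
$(P,y)\mapsto y^2(1+P)^{-\alpha}$. By \eqref{4.young} and $\mu+\lambda>0$, the
right-hand side tends to zero in $L^1(Q_T)$.
\end{proof}

This completes the existence proof. For the last statement of Theorem \ref{thm.weak},
we adapt the relative energy method; see \cite{FeNo12} for the heat-conducting case.

\begin{proposition}[Weak--strong uniqueness]
Let $(\bar\rho,\bar u,\bar p)\in C^2(\T^2\times[0,T])$ solve
\eqref{1.mass}--\eqref{1.ic} with $\bar\rho,\bar p>0$. Then every weak solution
$(\rho,u,p)$ equals $(\bar\rho,\bar u,\bar p)$.
\end{proposition}

\begin{proof}
Set $\bar w=\bar p^{1/\gamma}$, $y=w/\bar w$, $v=u-\bar u$,
$\Pi=\bar p(y^\gamma-1-\gamma(y-1))$, and
$$
  \cE=\int\Big(\frac12\rho|v|^2+\frac{\Pi}{\gamma-1}\Big),\quad
  \cD=\int(1+p)^{-\alpha}\Phi(\na v).
$$
Then $\cE=E+\int(\frac12\rho|\bar u|^2-m\cdot\bar u-w\bar w^{\gamma-1}/\alpha+\bar p)$.
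We use (S1) and test \eqref{1.mass} with $|\bar u|^2/2$, \eqref{1.mom} with $\bar u$, and (S4) with
$\bar w^{\gamma-1}/\alpha$. With $F=\pa_t\bar u+\bar u\cdot\na\bar u$, this gives,
for a.e.\ $t$,
\begin{align*}
  \cE(t)&\le\int_0^t\!\int\Big(J-\rho v\otimes v:\na\bar u-\Pi\diver\bar u
  +\big((1-y)\na\bar p-(\rho-\bar\rho)F\big)\cdot v\Big),\\
  J&=-y^{1-\gamma}\Phi(\na u)+2\St(\na u):\na\bar u-\big(1+(\gamma-1)(y-1)\big)\Phi(\na\bar u).
\end{align*}
By the concavity of $y^{\gamma-1}$, we have
$J\le-y^{1-\gamma}\Phi(\na u-y^{\gamma-1}\na\bar u)$ for $y>0$. Since
$(y^{\gamma-1}-1)^2\le C\Pi$, it follows that $J\le-c(1+p)^{-\alpha}\Phi(\na v)+C\Pi$.
This also holds on $\{y=0\}$, where $\Phi(\na u)=0$ by (S4).

It remains to estimate the term that is linear in $v$. Let $O=\{y>2\}$.
We have $1+p\le C\Pi$ in $O$, while $\rho+p\le C$ and $(1-y)^2\le C\Pi$ in $O^c$.
By \eqref{3.korn} and $\cE\le C$, the contribution of $O$ is at most
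$$
  C\|(1+w)1_O\|_{2/(2-\alpha)}\|v\|_{2/\alpha}\le C\sqrt{\cE}\sqrt{\cE+\cD}.
$$
In $O^c$, we split $v=v_1+v_2$ with $v_2={\mathcal G}*(1_Os(\na v))$. Then
$\|v_2\|_1\le C\sqrt{\cE\cD}$ and $\|v_1\|_{H^1}\le C\sqrt{\cE+\cD}$. This gives the
same bound for all terms except $\int_{O^c}(\rho-\bar\rho)F\cdot v_1$.

For that term, we use the Wasserstein distance $W_2$. The pull-back of $\rho$ by the
flow of $\bar u$ solves a continuity equation whose kinetic energy is at most $C\cE$,
and the pull-back of $\bar\rho$ is $\rho^0$. The Benamou--Brenier formula
\cite[Chapter 8]{AGS08} gives $W_2(\rho,\bar\rho)^2\le C\int_0^t\cE$.
An optimal plan sends $\rho1_{O^c}$ to some $\rho'\le\bar\rho$, and
$\|\bar\rho-\rho'\|_2^2\le C\int_O\rho\le C\cE$. By Loeper's inequality \cite{Loe06},
two densities of equal mass that are bounded by $M$ have $H^{-1}$ distance at most
$\sqrt M$ times their Wasserstein distance. Consequently,
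$$
  \|(\rho-\bar\rho)1_{O^c}\|_{H^{-1}}^2\le C\cE+C\int_0^t\cE.
$$
After absorbing $\cD$, we arrive at $\cE(t)\le C\int_0^t\cE$. Hence $\cE=0$ and then
$\cD=0$. This implies that $p=\bar p$, $\rho=\bar\rho$, and, by \eqref{3.korn},
$u=\bar u$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Extensions and open problems}\label{sec.open}

We close with the questions that our method does not answer.

\subsection{Three space dimensions}

The three-dimensional problem remains open. Equations \eqref{1.w} and the resulting
bounds hold in every dimension, but in three dimensions they are supercritical for
$\rho|u|^2$, and the gain in \eqref{3.ball} does not compensate for this.
Lemma \ref{lem.burk} is also specific to the plane.

\subsection{Further properties of the solutions}

We have not proved that the approximate densities or pressures converge strongly.
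We also do not claim that $\rho$ is a renormalized solution to \eqref{1.mass}, or that the
local entropy inequality holds for $\rho\eta$ in addition to $\rho e^{\alpha\eta}$.
The usual proofs require $\rho\na u\in L^1(Q_T)$, which our estimates do not provide.
Equality in (S3) and a local balance of the total energy are open as well.

\subsection{Other parameters and boundary conditions}

Theorem \ref{thm.conc} holds without (A4), but for $\beta>1/2$ we cannot exclude that
the limit violates (S3). For $\gamma\ge2$, the dyadic sum in Lemma \ref{lem.kin}
diverges. Neither case occurs under \eqref{1.phys}. In a bounded domain with no-slip
conditions, one would need versions of Lemmas \ref{lem.kin} and \ref{lem.p} up to the
boundary in order to conserve the total energy. A Fourier heat flux is a more serious
change, since it destroys the maximum principle for the fraction $\rho/w$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

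\end{document}
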